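# Noetherian extensions of quasianalytic classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasianalytic Denjoy–Carleman class is contained in a quasianalytic class whose local rings are Noetherian in all dimensions. The same is true of any countable family of functions from an arbitrary quasianalytic class. The larger class has excellent regular local rings, and satisfies Oka's coherence theorem and Artin's approximation theorem. Two consequences hold in every quasianalytic class: a formal solution of a system of equations is the Taylor series of a $C^\infty$ solution, and a function germ is topologically equivalent to a polynomial.

## 1. Introduction

We prove that the basic finiteness theorems of local analytic geometry hold for quasianalytic functions, once the class is suitably enlarged. Every quasianalytic Denjoy–Carleman class lies in a quasianalytic class whose local rings are Noetherian in every dimension. So does every countable family of functions from an arbitrary quasianalytic class (Theorem 5.2).

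Bierstone and Milman [BM1] established resolution of singularities in quasianalytic classes, and asked whether the local rings of a Denjoy–Carleman class are Noetherian. The classical proof is unavailable, because the Weierstrass theorems fail [Ch], [PR]. Belotto da Silva and Kiro [BK] have recently found quasianalytic Denjoy–Carleman classes whose local rings are not Noetherian in any dimension $\ge2$. They also prove Noetherianity in dimension two for certain weights, including the logarithmic ones. In general, then, an enlargement of the class is necessary.

Noetherianity means that an equation $g_1y_1+\dots+g_qy_q=f$ can be solved in the class whenever it can be solved formally. This is pointed out in [BM2, §1], with the suggestion that solutions may have to be sought in a larger quasianalytic class. Such solutions were found for $q=1$ by Nowak [N], and for one nonlinear equation in one unknown by Belotto da Silva, Biborski and Bierstone [BBB]. In these cases a solution is determined by its Taylor series. With several unknowns, a solution has to be chosen, and the division theorem of [BM2] provides only a $C^\infty$ one.

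Our method exploits this freedom of choice. We add to an arbitrary smooth solution a lacunary series of rapidly oscillating solutions of the homogeneous equation, and show that the sum can be adjoined to the class without creating a flat function. Section 3 gives a criterion for this in terms of formal arcs, and Section 4 describes the constraints that the equation imposes along an arc. The main theorem is stated in Section 5. The construction, and the choice of frequencies that allows all equations to be solved at once, are in Section 7.

Lacunary and generic functions were used to construct quasianalytic classes by Rolin, Speissegger and Wilkie [RSW] and by Le Gal [L]. Rolin, Sanz and Schäfke [RSS] reduce the quasianalyticity of a generated class to a question in one variable. We draw on these ideas. The new difficulty is that the adjoined function must satisfy a given singular equation.

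Section 6 contains two applications, valid in all quasianalytic classes: (1) the approximation theorems of Artin [A] and Tougeron [T2], for arbitrary systems of equations, with Artin's solutions taken in the enlarged class (Theorem 6.1); (2) topological algebraicity of function germs (Theorem 6.3), proved in the analytic case by Mostowski [Mo] for sets and by Bilski, Parusiński and Rond [BPR] for functions.

## 2. Quasianalytic classes

"Smooth" means $C^\infty$. Let $f$ be a smooth function, possibly vector-valued, on an open set $U\subset\mathbb R^n$. We put $f_\alpha=D^\alpha f/\alpha!$, and write $j^kf$ for the column formed by the $f_\alpha$, $|\alpha|\le k$. The Taylor series of $f$ at $a$ is $\hat f_a$, and $\mathcal F_a=\mathbb R[[x-a]]$. If $\gamma$ is an $n$-tuple of formal series with constant term $a\in U$, then $f(\gamma)$ means $\hat f_a(\gamma)$.

A *class* $\mathcal C$ consists of a sheaf of $\mathbb R$-algebras of smooth functions on each $\mathbb R^n$, with the following properties.

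(2.1) Polynomials belong to $\mathcal C$.

(2.2) Composites of $\mathcal C$-mappings are $\mathcal C$-mappings.

(2.3) Partial derivatives of members of $\mathcal C$ belong to $\mathcal C$.

(2.4) If $h$ is smooth, $c\in\mathbb R$, and $(x_i-c)h$ belongs to $\mathcal C$, then so does $h$.

(2.5) If a $\mathcal C$-mapping is a diffeomorphism, then its inverse is a $\mathcal C$-mapping.

The class is *quasianalytic* if, in addition:

(2.6) A member $f$ of $\mathcal C$ with $\hat f_a=0$ vanishes near $a$.

These are the axioms of [BM1, §3], in local form. The implicit function theorem holds in every class. We write $\mathcal C_a$ for the local ring at $a$, and call $\mathcal C$ *Noetherian* if all these rings are Noetherian, in all dimensions.

A family $\mathcal S$ of smooth functions, defined on open subsets of Euclidean spaces, generates a class $\langle\mathcal S\rangle$. Its members are the functions obtained locally from polynomials and members of $\mathcal S$ by finitely many of the operations (2.2)–(2.5).

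**Examples 2.7.** Let $m=\{m_k\}$ be a positive logarithmically convex sequence with $\sum m_k/((k+1)m_{k+1})=\infty$. The *quasianalytic Denjoy–Carleman class* $\mathcal C_m$ is defined by locally uniform bounds $|f_\alpha|\le AB^{|\alpha|}m_{|\alpha|}$. It satisfies (2.1)–(2.6) if it is closed under differentiation, and in any case it is contained in a quasianalytic class [BM1, §4].

The smooth functions that are locally definable in a polynomially bounded o-minimal expansion of the real field also form a quasianalytic class [Mi].

**Definition 2.8.** A *formal class* $\mathcal B$ consists of subalgebras of the rings $\mathbb R[[x_1,\dots,x_n]]$, $n\ge0$, that contain the polynomials and are closed under the following operations: substitution of series without constant term, differentiation, division by a coordinate when it is possible, and inversion of formal diffeomorphisms.

The Taylor series at the origin of a quasianalytic class form a formal class. Indeed, if $x_i$ divides $\hat f_0$, then $f$ vanishes on $\{x_i=0\}$ near $0$, by (2.6).

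## 3. Formal arcs

An *arc* is a tuple of series in $t\,\mathbb R[[t]]$. Put $\mathbb K=\mathbb R((t))$. The first lemma is a version of the smoothing argument of Néron (cf. [G]).

**Lemma 3.1.** *Let $\mathcal B$ be a formal class. Every arc $\hat w$ can be written $\hat w=W(t,\hat v)$, where $W(t,v)$ is a tuple of series in $\mathcal B$, and $\hat v$ is an arc such that $h(t,\hat v)\ne0$ for every nonzero $h(t,v)$ in $\mathcal B$.*

*Proof.* Choose a representation $\hat w=W(t,\hat v)$ with as few variables $v$ as possible. Suppose that $h\ne0$ and $h(t,\hat v)=0$. The series $h(t,\hat v+u)$ is nonzero. Replacing $h$ by a derivative with respect to $v$, we may therefore assume that $h(t,\hat v)=0$ and that $\partial_vh(t,\hat v)$ has finite order $c$.

Write $\hat v=p(t)+t^{c+1}\hat u$, where $p$ is polynomial and $\hat u$ is an arc. Then
$$h(t,p+t^{c+1}u)\equiv t^{c+1}\,\partial_vh(t,\hat v)\cdot(u-\hat u)\pmod{t^{2c+2}}.$$
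So the left side equals $t^{2c+1}h'(t,u)$, where $h'$ is in $\mathcal B$, $h'(t,\hat u)=0$ and $\partial_uh'(0)\ne0$. By the implicit function theorem, one component of $\hat u$ is given by a series of $\mathcal B$ in $t$ and the other components. This contradicts minimality. ∎

The next lemma is a case of Tougeron's implicit function theorem [T1, Ch. III].

**Lemma 3.2.** *Let $G(t,w)$ be a smooth germ at $0$ with values in $\mathbb R^d$. Let $\hat w$ be an arc such that $G(t,\hat w)=0$ and $\partial_wG(t,\hat w)$ has rank $d$ over $\mathbb K$. Then $G(t,w(t))=0$ for some smooth germ $w(t)$ with Taylor series $\hat w$.*

*Proof.* By Borel's lemma, $\hat w$ is the Taylor series of a smooth germ $w^0(t)$. Fixing all but $d$ of the unknowns equal to the corresponding components of $w^0$, we may assume that $A=\partial_wG(t,w^0)$ is square and that $\delta=\det A$ is not flat. We have
$$G(t,w^0+\delta u)=G(t,w^0)+\delta Au+\delta^2Q(t,u),$$
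where $Q$ is smooth and $Q=O(|u|^2)$. Let $A^*$ be the adjugate of $A$. It suffices to solve
$$\delta^{-2}A^*G(t,w^0)+u+A^*Q(t,u)=0.$$
The first term is smooth and flat at $0$. The implicit function theorem gives a solution $u(t)$ with $u(0)=0$, and the equation shows that it is flat. ∎

**Definition 3.3.** Let $\mathcal S$ be a family of smooth functions. An *$\mathcal S$-system* is a finite set of equations in unknowns $w=(w_1,\dots,w_m)$, each of which is either polynomial in $(t,w)$ or of the form
$$w_{i_0}=F_\alpha(w_{i_1},\dots,w_{i_n}),\qquad F\in\mathcal S.$$
We say that $\mathcal S$ *lifts arcs* if every solution $\hat w\in\mathbb R[[t]]^m$ of an $\mathcal S$-system is the Taylor series of a smooth solution $w(t)$ near $t=0$. Here $\hat w$ may have constant terms.

**Proposition 3.4.** *If $\mathcal S$ lifts arcs, then $\langle\mathcal S\rangle$ is quasianalytic.*

*Proof.* We first show that the lifting property persists when we adjoin a function $H$ obtained from $\mathcal S$ by one operation. Fix a system and a formal solution. It is enough to replace each equation $w_0=H_\alpha(w')$ by $\mathcal S$-equations, perhaps in more unknowns, with two properties: the formal solution extends to them, and they imply the original equation for smooth solutions with that Taylor series.

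This is immediate for polynomials, restrictions and derivatives. For composites it follows from the chain rule.

If $H$ is a component of $F^{-1}$, introduce $v$ and $s$ with $F(v)=w'$ and $s\det dF(v)=1$. Then $H_\alpha(w')$ is a polynomial in $v$, $s$ and the $F_\beta(v)$.

Suppose that $F=(x_1-c)H$. If $\hat w'_1=c$, use the equations $w'_1=c$ and $w_0=F_{\alpha+(1,0,\dots,0)}(w')$. Otherwise, multiply $w_0=H_\alpha(w')$ by $(w'_1-c)^{\alpha_1+1}$. The right side becomes a polynomial in $w'_1$ and the $F_\beta(w')$. The factor can be cancelled along a smooth solution, since it is not flat.

A system with a given formal solution involves only finitely many germs. Hence $\langle\mathcal S\rangle$ lifts arcs.

Now let $F\in\langle\mathcal S\rangle$, and suppose that $F(a+tv)$ is flat at $t=0$. The system $w'=a+tv$, $w_0=F(w')$, $w_0=0$ has a formal solution, so $F(a+tv)=0$ for small $t$. On any open segment in the domain of $F$, the points where the restriction of $F$ is flat therefore form an open and closed set. This gives (2.6). ∎

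## 4. Linear equations

Let $\mathcal C$ be a quasianalytic class, let $U\subset\mathbb R^n$ be open, and let $g_1,\dots,g_q\in\mathcal C(U)$. We consider the equation
$$g\cdot y=g_1y_1+\dots+g_qy_q=f.\tag{4.1}$$

**Theorem 4.2** (Bierstone and Milman [BM2, Thm. 1.1]). *Let $f\in C^\infty(U)$. If (4.1) has a formal solution at every point of $U$, then it has a solution in $C^\infty(U)^q$.*

Leibniz's rule gives matrices $M_k$ with entries in $\mathcal C(U)$ such that $j^k(g\cdot y)=M_k\,j^ky$.

**Lemma 4.3.** *Let $f\in\mathcal C(U)$. If (4.1) has a formal solution at $a$, then it has a smooth solution near $a$.*

*Proof.* Let $M_k^+$ be $M_k$ with the additional column $j^kf$. By Krull's theorem, (4.1) is formally solvable at $x$ if and only if $M_k(x)$ and $M_k^+(x)$ have the same rank for every $k$.

We prove the following by induction on $d$: if $\varphi:(\mathbb R^d,0)\to(U,a)$ is a $\mathcal C$-mapping, then (4.1) is formally solvable at $\varphi(z)$ for all $z$ near $0$. The lemma then follows from Theorem 4.2, on taking $\varphi(z)=a+z$. The case $d=0$ is the hypothesis.

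Let $\varphi$ be defined on a ball $B$ centred at $0$. The ring $A=\mathcal C(B)$ embeds in $\mathbb R[[z]]$. Composing the jets of the formal solution with $\hat\varphi_0$, we see that $M_k\circ\varphi$ and $M_k^+\circ\varphi$ have the same rank $\rho_k$ over $A$.

We now use initial exponents, as in [BM2, §4]. Let $I\subset A[[u]]$ be the ideal generated by the series $\sum_\alpha(g_{i,\alpha}\circ\varphi)u^\alpha$. Its truncation at degree $k$ is the column span of $M_k\circ\varphi$. Order the exponents by degree and then lexicographically, and let $\mathcal D$ be the set of least exponents of nonzero elements of $I$. Then $\rho_k$ is the number of $\alpha\in\mathcal D$ with $|\alpha|\le k$.

By Dickson's lemma, $\mathcal D$ is a finite union of sets $\alpha^j+\mathbb N^n$. Choose elements of $I$ with least exponents $\alpha^j$, and let $\delta\ne0$ be the product of their initial coefficients. If $\delta(z)\ne0$, then evaluation of these elements and their monomial multiples at $z$ gives
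$$\operatorname{rank}M_k(\varphi(z))\ge\rho_k\ge\operatorname{rank}M_k^+(\varphi(z))\quad\text{for all }k.$$

It remains to treat the zeros of $\delta$. By resolution of singularities [BM1, Thm. 5.9], there is a proper $\mathcal C$-mapping $\sigma$ from a $d$-manifold onto a neighbourhood of $0$, such that $\{\delta\circ\sigma=0\}$ is locally a union of coordinate hyperplanes. At each point of $\sigma^{-1}(0)$, apply the induction hypothesis to the restrictions of $\varphi\circ\sigma$ to these hyperplanes. Since $\sigma$ is proper, this accounts for all zeros of $\delta$ near $0$. ∎

Let $\mathcal R=\{r\in C^\infty(U)^q:g\cdot r=0\}$ be the module of smooth relations.

**Lemma 4.4.** *Every formal relation among the $g_i$ at a point $a\in U$ is the Taylor series of an element of $\mathcal R$.*

*Proof.* Let $r^0\in C^\infty(U)^q$ have the given Taylor series. Then $g\cdot r^0$ is flat at $a$. By [T1, Ch. V, Lemme 2.4], it is a product $\chi h$ of smooth functions flat at $a$, with $\chi>0$ away from $a$.

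The function $h$ belongs formally to the ideal $(g)$ at every point: at $a$ because it is flat, and elsewhere because $\chi$ is invertible. Thus $h=g\cdot r^1$ by Theorem 4.2. Take $r^0-\chi r^1$. ∎

**Lemma 4.5.** *Let $\gamma\in\mathbb R[[t]]^n$, with $\gamma(0)=a\in U$, and let $k\in\mathbb N$. Let $V$ be the $\mathbb K$-span of the vectors $j^kr(\gamma)$, $r\in\mathcal R$. For large $l$, $V$ is the image of $\ker_{\mathbb K}M_l(\gamma)$ under the projection from $l$-jets to $k$-jets.*

*Proof.* Consider the homomorphism
$$\mathcal F_a\to\mathbb K[[u]],\qquad F\mapsto F(\gamma+u)=\sum F_\alpha(\gamma)u^\alpha.$$
It is flat, being the composite of $\mathcal F_a\subset\mathcal F_a[[t]]\cong\mathbb R[[t,u]]$ with localization and completion at the prime $(u)$. By Lemma 4.4, the relations among the $g_i(\gamma+u)$ over $\mathbb K[[u]]$ are therefore generated by the $r(\gamma+u)$, $r\in\mathcal R$. Since
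$$u_i\,r(\gamma+u)=(x_ir)(\gamma+u)-\gamma_i\,r(\gamma+u),$$
the truncations of all these relations at degree $k$ form exactly $V$.

Let $I$ be the ideal generated by the $g_i(\gamma+u)$. By the Artin–Rees lemma, $I\cap(u)^{l+1}\subset(u)^{k+1}I$ for large $l$. So every relation modulo $(u)^{l+1}$ agrees modulo $(u)^{k+1}$ with an exact relation. ∎

## 5. Noetherian extensions

**Definition 5.1.** A family $\mathcal S$ of smooth functions is *dominated* if there is a sequence of positive numbers $A_k$ such that $f_\alpha(a)=O(A_{|\alpha|})$ for every $f\in\mathcal S$ and every $a$ in the domain of $f$. The implied constant may depend on $f$ and $a$, and the sequence may grow arbitrarily fast.

A Denjoy–Carleman class $\mathcal C_m$ is dominated, with $A_k=k!\,m_k$. Every countable family is dominated, by a diagonal argument using compact exhaustions of the domains.

**Theorem 5.2** (Extension theorem). *Every dominated subfamily of a quasianalytic class is contained in a Noetherian quasianalytic class. In particular, this holds for every quasianalytic Denjoy–Carleman class, and for every countable subfamily of any quasianalytic class.*

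The proof is given in Section 7. The following properties of the larger class are then automatic.

**Corollary 5.3.** *Let $\mathcal Q$ be a Noetherian quasianalytic class. Then:*

1. *each $\mathcal Q_a$ is an excellent regular local ring with completion $\mathcal F_a$;*
2. *the sheaf $\mathcal Q$ on $\mathbb R^n$ is coherent.*

*Proof.* By (2.4), the maximal ideal $\mathfrak m_a$ is generated by the $x_i-a_i$, and the completion is $\mathcal F_a$. Hence $\mathcal Q_a$ is regular of dimension $n$. It contains its residue field $\mathbb R$, and has derivations $\partial_i$ with $\partial_ix_j=\delta_{ij}$. Such a ring is excellent [Ma, Thm. 102].

For (2), extend a given map $\mathcal Q_a^q\to\mathcal Q_a$ to a finite free resolution of its cokernel. Represent the resolution by a complex on a ball around $a$. We must show that it remains a resolution at nearby points $x$.

By the Buchsbaum–Eisenbud criterion [BE], this depends only on the ranks of the matrices over $\mathcal Q_x$, and on lower bounds for the heights of their ideals of minors. The ranks are constant, by quasianalyticity. So it suffices to show that the height of a finitely generated ideal $I$ does not drop near $a$.

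We may assume that $I_a$ is proper. Let $d=\dim\mathcal Q_a/I_a$. Choose a linear map $L$ to $\mathbb R^d$ such that $I_a+(L-L(a))$ has finite colength $c$. By semicontinuity of matrix rank, $I_x+(L-L(x))+\mathfrak m_x^{c+1}$ has colength at most $c$ for $x$ near $a$. Nakayama's lemma gives $\mathfrak m_x^c\subset I_x+(L-L(x))$. Hence $\dim\mathcal Q_x/I_x\le d$. ∎

**Remark 5.4.** The class given by Theorem 5.2 generates a polynomially bounded o-minimal structure, by [RSW]. It is not canonical, and the proof gives no bound on the loss of regularity. We leave two questions open.

*Can the hypothesis of domination be removed? For a Denjoy–Carleman class $\mathcal C_m$, can the extension be chosen so that each of its germs satisfies the Denjoy–Carleman bounds for some sequence $\{m_{pk}\}_k$?*

## 6. Applications

In this section $\mathcal C$ is an arbitrary quasianalytic class.

We use Popescu's theorem [Po] in the following form. Let $A\to B$ be a regular homomorphism of Noetherian rings, with $B$ local. Then every $A$-homomorphism from a finitely generated $A$-algebra to $B$ factors through an algebra $A[z,v]/(H)$ in which the square matrix $\partial H/\partial v$ is invertible.

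### Approximation

**Theorem 6.1.** *Let $G(x,y)$ be a tuple of germs of class $\mathcal C$ at $0\in\mathbb R^n\times\mathbb R^p$. Let $\hat y(x)$ be a formal solution of $G(x,y)=0$, with $\hat y(0)=0$.*

1. *There is a smooth solution with Taylor series $\hat y$.*
2. *There is a quasianalytic class $\mathcal Q$ containing $G$ such that, for every $k$, some solution of class $\mathcal Q$ agrees with $\hat y$ to order $k$.*

*Any Noetherian quasianalytic class containing $G$ can be used in (2). If $\mathcal C$ is a Denjoy–Carleman class, a single $\mathcal Q\supset\mathcal C$ therefore serves for all systems.*

*Proof.* By Theorem 5.2, $G$ belongs to a Noetherian quasianalytic class $\mathcal Q$. Put $X=(x,y)$ and $\hat u=y-\hat y(x)$. Then $\hat G=\hat M\hat u$ for some matrix $\hat M$ over $\mathbb R[[X]]$. Regard $G=Mu$ as a polynomial system over $\mathcal Q_0$ in the unknowns $M$ and $u$.

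The map $\mathcal Q_0\to\mathbb R[[X]]$ is regular, by Corollary 5.3. Apply Popescu's theorem, and let $\hat z,\hat v$ be the images of $z,v$. After a translation, they have no constant terms. Solving $H=0$ for $v$ by the implicit function theorem, we obtain germs $M(X,z)$ and $u(X,z)$ of class $\mathcal Q$ such that
$$G(X)=M(X,z)\,u(X,z),\qquad u(X,\hat z(X))=y-\hat y(x).$$

For (1), substitute for $z$ a smooth germ $z(X)$ with Taylor series $\hat z$. For (2), substitute the truncation of $\hat z$ at degree $k\ge1$. In either case, the derivative of $u(X,z(X))$ with respect to $y$ at $0$ is the identity. The equation $u(X,z(X))=0$ defines the required solution $y(x)$. ∎

**Corollary 6.2.** *Two function germs of class $\mathcal C$ that differ by a formal change of coordinates differ by a smooth change of coordinates.*

Indeed, Theorem 6.1 applies to the equation $f_1(y)=f_2(x)$.

### Topological algebraicity

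**Theorem 6.3.** *Let $f$ be a germ of class $\mathcal C$ at $0\in\mathbb R^n$. There is a germ of homeomorphism $h$ of $(\mathbb R^n,0)$ such that $f\circ h$ is a polynomial. The polynomial can be chosen to depend only on $\hat f_0$.*

In particular, two germs with the same Taylor series are topologically equivalent even if they belong to different quasianalytic classes.

We apply the construction of [Mo] and [BPR] to $\hat f_0$, and use Theorem 6.1 to return to $f$. Let $\mathcal N$ be the class generated by the polynomials. Its members are analytic and belong to every class. The next lemma is the nested parametrization theorem of [BPR], for formal solutions.

**Lemma 6.4.** *Let $\hat Y(x_0,\dots,x_n)$ be a formal solution of a polynomial system $P(x,Y)=0$, where each $\hat Y_j$ depends only on $x_0,\dots,x_{i(j)}$. Then there is a solution $Y(x,z)$ of class $\mathcal N$, with $Y_j$ depending only on $x_0,\dots,x_{i(j)}$ and $z$, such that $\hat Y=Y(x,\hat z(x))$ for some formal $\hat z$ with $\hat z(0)=0$.*

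*Proof.* We use induction on the number of variables $x$, the case of no variables being trivial. Put $R=\mathbb R[[x_0,\dots,x_{n-1}]]$. After substituting the $\hat Y_j$ with $i(j)<n$, regard $P$ as a system over $R[x_n]$ in the remaining unknowns $Y'$.

The map $R[x_n]\to R[[x_n]]$ is regular. Popescu's theorem gives tuples $H$ and $Z$, and a matrix $Q$, over $R[x_n,z,v]$, with $P(Z)=QH$. It also gives a formal zero $(\hat z,\hat v)$ of $H$ at which $\partial H/\partial v$ is invertible and $Z=\hat Y'$. We may translate so that this zero has no constant term.

The identity $P(Z)=QH$ is a finite polynomial system in the $\hat Y_j$, $i(j)<n$, and the coefficients in $R$ of $H$, $Z$ and $Q$. Parametrize all of these by induction. Then solve $H=0$ for $v$, and put $Y'=Z$. ∎

We also need the following theorem of Parusiński and Păunescu [PP, Thm. 3.3, Props. 1.3 and 3.7]. Let $p_i(x_0,\dots,x_i,z)$, $1\le i\le n$, be real analytic germs, each a monic polynomial in $x_i$ whose other coefficients vanish on $\{x=0\}$. Put $p_0=1$. Assume that
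$$\operatorname{disc}_{x_i}\big((p_i)_{\rm red}\big)=(\text{unit})\cdot x_0^{q_i}\,p_{i-1},\qquad 1\le i\le n,\tag{6.5}$$
where the discriminant of $1$ is $1$. Then there is a germ of homeomorphism $(z,x)\mapsto(z,\Psi_z(x))$ with these properties: $\Psi_z$ fixes $0$, preserves $x_0$, and maps $\{p_n(\cdot,0)=0\}$ onto $\{p_n(\cdot,z)=0\}$; moreover, $\Psi$ is analytic in $z$, and $\partial_z\Psi$ is continuous.

*Proof of Theorem 6.3.* We may assume that $f(0)=0$ and $f\ne0$. Write $x'=(x_1,\dots,x_n)$ and $\hat f_0=\sum_{i\ge1}x_iB_i$. After a linear change of $x'$, formal Weierstrass preparation gives
$$x_0-\sum x_iB_i=(\text{unit})\cdot p_n.\tag{6.6}$$
Successively construct formal Weierstrass polynomials $p_{n-1},\dots,p_1$ satisfying (6.5). At each step, remove the largest power of $x_0$ from the discriminant and make a linear change of $x_1,\dots,x_{i-1}$.

Up to a constant, the left side of (6.5) is the first nonzero generalized discriminant of $p_i$, and the generalized discriminants are universal polynomials in the coefficients. Consider the polynomial system consisting of (6.5), (6.6), the vanishing of the earlier generalized discriminants, and an expression of each nonleading coefficient of $p_i$ as a combination of $x_0,\dots,x_{i-1}$. Lemma 6.4 gives a solution of class $\mathcal N$ depending on parameters $z$. The theorem just quoted applies to it.

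By (6.6) and the implicit function theorem, $\{p_n=0\}$ is now a graph $x_0=F(x',z)$, with $F$ of class $\mathcal N$. Substituting $z=\hat z(x_0,x')$ and then $x_0=\hat f_0(x')$, we get
$$\hat f_0=F(x',\hat\zeta),\qquad\text{where }\hat\zeta=\hat z(\hat f_0(x'),x').$$
By Theorem 6.1, there is a smooth germ $\zeta$ with $\zeta(0)=0$ and $f(x')=F(x',\zeta(x'))$.

Let $H_z(x')$ consist of the last $n$ components of $\Psi_z(F(x',0),x')$. Then $(z,x')\mapsto(z,H_z(x'))$ is a germ of homeomorphism, and $F(H_z(x'),z)=F(x',0)$. Define
$$\eta(x')=H_{\zeta(x')}^{-1}(x').$$
This map is continuous, and $f(x')=F(\eta(x'),0)$.

A point of $\eta^{-1}(c)$ is a fixed point of $x'\mapsto H_{\zeta(x')}(c)$. Since $\partial_zH$ is continuous and vanishes on $\{x'=0\}$, the latter map has Lipschitz constant less than $1$ near $0$, uniformly for small $c$. So $\eta$ is injective. By invariance of domain, it is a germ of homeomorphism.

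Thus $f$ is topologically equivalent to the analytic germ $F(x',0)$, which was constructed from $\hat f_0$ alone. By [BPR, Thm. 1.2], every real analytic function germ becomes a polynomial after a homeomorphism of the source. ∎

## 7. Proof of the extension Theorem 5.2

We begin with a coarse measure of the growth of Taylor coefficients, which is unaffected by the operations of a class.

### Moderate growth

Put $\ell_\nu=\nu!$, and let $\exp_k$ be the $k$-th iterate of the exponential. For a formal series $F$, let $\|F\|_N$ be the largest modulus of a coefficient of degree at most $N$.

A *scale* is a sequence $b=(b_\nu)_{\nu\in J}$ with $b_\nu\ge\nu$, indexed by an infinite set $J$ of positive integers. A sequence $(X_\nu)_{\nu\in J}$ is *$b$-moderate* if $|X_\nu|\le\exp_k(b_\nu)$ for some $k$ and all large $\nu\in J$. The $b$-moderate sequences include $(\ell_\nu)$, and are closed under sums, products and exponentials.

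A series $F$ is *$b$-moderate* if the sequence $\|F\|_{c\ell_\nu}$ is $b$-moderate for every $c\in\mathbb N$. A smooth function is *$b$-moderate* if its Taylor series at every point is.

**Lemma 7.1.** *(1) The $b$-moderate functions form a class.*

*(2) Fix an integer $e\ge1$. The series $F$ such that $\|F\|_{e\ell_\nu-C}$ is $b$-moderate, for some constant $C=C(F)$, form a formal class $\mathcal B_e$.*

*Proof.* Let $H$ be obtained by a ring operation, or by one operation of Definition 2.8, from series with $\|\cdot\|_{N+1}\le X$, where $X,N\ge1$. Then
$$\|H\|_N\le(CX)^{CN}.\tag{7.2}$$
Here $C$ depends only on the numbers of variables and, for an inverse, on the linear part.

This is clear for ring operations, derivatives and division by a coordinate. For a composite or an inverse, truncate the given series at degree $N$. The truncations are bounded by $CX$ on the complex polydisc of radius $1/2$. Their composite or inverse is therefore holomorphic and bounded by $CX$ on a polydisc of radius $1/(CX)$, after increasing $C$. Cauchy's inequalities give (7.2).

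Both assertions follow from (7.2). ∎

### Perturbing a solution

Fix an equation (4.1) with a smooth solution $y^0$ on $U$. Choose a countable dense subset of $\mathcal R$, for the $C^\infty$ topology. List all pairs $(r,\theta)$, where $r$ belongs to this subset and $\theta$ is a polynomial on $\mathbb R^n$ of degree at most $2$ with rational coefficients.

Divide the positive integers into consecutive blocks $I_1,I_2,\dots$, with $I_j$ of length $j$. If $\nu$ is the $s$-th element of its block, let $(r_\nu,\theta_\nu)$ be the $s$-th pair in the list. Thus each pair occurs in every sufficiently long block.

Let $K_1\subset K_2\subset\cdots$ be compact subsets of $U$ whose interiors cover $U$. Choose an increasing sequence $\beta_\nu\ge\nu$ such that $\beta_\nu$ bounds, on $K_\nu$, all derivatives of order at most $\ell_{\nu+1}$ of
$$y^0,\quad r_1,\dots,r_\nu,\quad\theta_1,\dots,\theta_\nu.$$
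Choose increasing integers $N_j$ with $N_j>\beta_\nu$ for all $\nu\in I_j$. Put $\lambda_0=1$, and
$$\lambda_\nu=\exp_{\nu N_j}(1),\qquad\nu\in I_j.$$
Since $\nu\ge j$ and $N_j\ge j$, we have
$$\lambda_\nu\ge\exp_j\big(\max\{\beta_\nu,\lambda_{\nu-1}\}\big),\qquad\nu\in I_j.\tag{7.3}$$
Define
$$y=y^0+\sum_{\nu\ge1}Y_\nu,\qquad Y_\nu=\lambda_\nu^{-\ell_\nu}\,r_\nu\cos(\lambda_\nu\theta_\nu).\tag{7.4}$$

If $\nu'\le\nu$ and $|\alpha|=N\le\ell_{\nu+1}$, then
$$|D^\alpha Y_{\nu'}|\le(N+1)!\,\beta_\nu^{N+1}\lambda_{\nu'}^{N-\ell_{\nu'}}\quad\text{on }K_\nu.$$
In particular, by (7.3), all derivatives of $Y_\nu$ of order less than $\ell_\nu$ are bounded by $2^{-\nu}$ on $K_\nu$, for large $\nu$. So (7.4) converges in $C^\infty(U)^q$, and $g\cdot y=f$.

For fixed $c$ and large $\nu$, we have $c\ell_\nu<\ell_{\nu+1}$. The first of these two estimates controls the terms before $Y_\nu$, and the second controls the terms after it. We obtain:

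(7.5) *For all $a\in U$ and $c\in\mathbb N$, the sequences $\|\hat y_a\|_{\ell_\nu-1}$ and $\|(y-Y_\nu)^\wedge_a\|_{c\ell_\nu}$ are moderate for the scale $\max\{\beta_\nu,\lambda_{\nu-1}\}$. The function $y$ is moderate for the scale $(\lambda_\nu)$.*

We call a scale $b=(b_\nu)_{\nu\in J}$ *admissible for $y$* if $J$ is a union of blocks and
$$\max\{\beta_\nu,\lambda_{\nu-1}\}\le b_\nu,\qquad\exp_j(b_\nu)\le\lambda_\nu\qquad(\nu\in I_j\subset J).\tag{7.6}$$
In this case every $b$-moderate sequence is $o(\lambda_\nu)$, and each relation $r$ in our list is $b$-moderate.

### Critical arcs

The following lemma is the main step. It will supply the rank hypothesis of Lemma 3.2.

**Lemma 7.7.** *Let $b$ be admissible for $y$, and let $s\ge1$. For $1\le p\le s$, let $\gamma_p(t,w)$ and $P_p(t,w)$ be tuples of $b$-moderate series, with $a_p=\gamma_p(0)\in U$. Put*
$$S(t,w,\mu)=\sum_{p=1}^s\mu_p\cdot\big(j^ky(\gamma_p(t,w))-P_p(t,w)\big),$$
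*where the $\mu_p$ are rows of new variables. There is no arc $(\hat w,\hat\mu)$ with all of the following properties:*

1. *$\partial_wS$ and $\partial_\mu S$ vanish at $(t,\hat w,\hat\mu)$;*
2. *the tuples $\bar\gamma_p=\gamma_p(t,\hat w)$ are nonconstant and pairwise distinct;*
3. *for each $p$, there is $r\in\mathcal R$ with $\hat\mu_p\cdot j^kr(\bar\gamma_p)\ne0$.*

*Proof.* Suppose that there is such an arc. Let $e$ be the least of the orders of the $\bar\gamma_p-a_p$, and assume that it is attained for $p=1$. "Moderate" will mean $b$-moderate.

We will control the arc up to degree about $e\ell_\nu$. Because the arc is critical, this controls the contribution of $Y_\nu$ to $S$ up to twice that degree. The oscillation of $Y_\nu$ then gives a contradiction.

*Step 1. We may assume that the components of $(\hat w,\hat\mu)$ lie in $\mathcal B_e$.*

Substitute $w=w^0(t)+t^ew'$, where $w^0$ is the truncation of $\hat w$ at degree $e$. This preserves the hypotheses, and makes every $\gamma_p-a_p$ divisible by $t^e$. The coefficients of $j^ky(\gamma_p)$ of degree less than $e(\ell_\nu-k)$ then involve only coefficients of $\hat y_{a_p}$ of degree less than $\ell_\nu$. By (7.5) and (7.2), $S$ belongs to $\mathcal B_e$.

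Apply Lemma 3.1 to $\mathcal B_e$, and write $(\hat w,\hat\mu)=W(t,\hat v)$. The series $\partial_wS$ and $\partial_\mu S$ vanish identically on $(t,W(t,v))$. Replace $\hat v$ by a polynomial truncation of high degree. The resulting arc lies in $\mathcal B_e$ and satisfies (1). Properties (2) and (3), and the orders of the $\bar\gamma_p-a_p$, are preserved if the degree is high enough.

*Step 2. Choice of a relation and a phase.*

For each $p$, the $r\in\mathcal R$ with $\hat\mu_p\cdot j^kr(\bar\gamma_p)=0$ form a proper closed linear subspace. So some $r$ in our dense subset satisfies (3) for all $p$ at once.

Next choose a rational polynomial $\theta$ of degree at most $2$ such that the $2s$ series
$$\phi_\sigma=\pm\big(\theta(\bar\gamma_p)-\theta(a_p)\big),\qquad\sigma=(p,\pm),$$
are distinct, and such that $\phi:=\phi_{(1,+)}=\kappa t^e+\cdots$ with $\kappa\ne0$.

Each requirement excludes a linear subspace of the space of real polynomials of degree at most $2$. We check that these subspaces are proper. For the requirements involving only one $p$, this is clear. Let $\gamma,\gamma'$ be two of the $\bar\gamma_p$.

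If $\theta(\gamma)+\theta(\gamma')$ were always constant, then taking $\theta=x_l$ and $\theta=x_l^2$ would show that each $\gamma_l$ is constant. If $\theta(\gamma)-\theta(\gamma')$ were always constant, then $\gamma-\gamma'$ would be a constant vector, with some nonzero component $l$. Taking $\theta=x_l^2$, and then $\theta=x_lx_m$, would show that $\gamma'$ is constant. Both conclusions contradict (2).

From now on, $\nu$ tends to infinity through the infinite set of indices in $J$ for which $(r_\nu,\theta_\nu)=(r,\theta)$. The symbol $X_\nu$ denotes a moderate sequence that may change from line to line.

*Step 3. An upper bound.*

By Step 1, there is a constant $C$ such that the truncation $(w^\nu,\mu^\nu)$ of $(\hat w,\hat\mu)$ at degree $L=e\ell_\nu-C$ has moderate coefficients. Put $\gamma_p^\nu=\gamma_p(t,w^\nu)$. Since $w^\nu$ is a polynomial, (7.2) shows that $\|\gamma_p^\nu\|_{c\ell_\nu}$ is moderate for every $c$.

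The series $S$ is linear in $\mu$, so (1) implies that $S$ itself vanishes on the arc. By (1) and Taylor's formula,
$$S(t,w^\nu,\mu^\nu)\equiv0\pmod{t^{2L+2}}.$$
Set
$$E^\nu(t)=\sum_p\mu_p^\nu\cdot j^k\big(r\cos(\lambda_\nu\theta)\big)(\gamma_p^\nu).$$
The congruence says that
$$\lambda_\nu^{-\ell_\nu}E^\nu\equiv\sum_p\mu_p^\nu\cdot\big(P_p(t,w^\nu)-j^k(y-Y_\nu)(\gamma_p^\nu)\big)\pmod{t^{2L+2}}.$$
By (7.5) and (7.2), it follows that
$$\|E^\nu\|_{2L}\le X_\nu\lambda_\nu^{\ell_\nu}.\tag{7.8}$$

We now isolate one exponential in $E^\nu$. Let $\lambda$ be an indeterminate, and let $i=\sqrt{-1}$. Write
$$j^k(r\exp(\pm i\lambda\theta))=R_\pm(x,\lambda)\exp(\pm i\lambda\theta).$$
Then $R_\pm$ is polynomial in $\lambda$, and $R_\pm(x,0)=j^kr$. For $\sigma=(p,\pm)$ and $0\le h<2s$, define elements of $\mathbb C[[t]][\lambda]$ by
$$Q_\sigma=\hat\mu_p\cdot R_\pm(\bar\gamma_p,\lambda),\qquad Q_{\sigma h}=(\partial_t+i\lambda\phi_\sigma')^hQ_\sigma,\qquad\Delta=\det(Q_{\sigma h}).$$
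Each $Q_\sigma$ is nonzero, by the choice of $r$. The leading coefficient of $\Delta$ in $\lambda$ is the product of those of the $Q_\sigma$ and the Vandermonde determinant of the $i\phi'_\sigma$. Hence $\Delta\ne0$.

Let a superscript $\nu$ denote the same objects formed from $\mu_p^\nu$ and $\gamma_p^\nu$. The degrees in $\lambda$ of $\Delta$, of $\Delta^\nu$ and of the cofactors of $(Q^\nu_{\sigma h})$ are bounded by a constant $d$. Each coefficient of a power of $\lambda$ in $\Delta^\nu$ or in these cofactors has moderate norm $\|\cdot\|_{2L}$. Also, $\Delta^\nu\equiv\Delta\pmod{t^{L-2s}}$.

There are constants $c^\nu_\sigma$ of modulus $1/2$ such that
$$\partial_t^hE^\nu=\sum_\sigma c^\nu_\sigma\,Q^\nu_{\sigma h}(t,\lambda_\nu)\exp(i\lambda_\nu\phi^\nu_\sigma),\qquad0\le h<2s.$$
Put $F^\nu(t,\lambda)=\Delta^\nu(t,\lambda)\exp(i\lambda\phi^\nu(t))$. Cramer's rule and (7.8) give
$$\|F^\nu(\cdot,\lambda_\nu)\|_{2L-2s}\le X_\nu\lambda_\nu^{\ell_\nu+d}.\tag{7.9}$$

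*Step 4. A lower bound.*

Give the monomial $t^l\lambda^m$ the weight $l-em$. Let $\omega$ be the least weight occurring in $\Delta$, and write the part of that weight as
$$\Delta_\omega=\sum_{m=0}^d\delta_m\,t^{\omega+em}\lambda^m.$$
For large $\nu$, this is also the part of least weight of $\Delta^\nu$. The part of least weight of $\exp(i\lambda\phi^\nu)$ is $\exp(i\kappa\lambda t^e)$, of weight $0$.

For $N\ge d$, the coefficient of $t^{\omega+eN}$ in $F^\nu$ is therefore a polynomial in $\lambda$ of degree at most $N$. Its coefficient of $\lambda^N$ is
$$\frac{(i\kappa)^N}{N!}\,\chi(N),\qquad\chi(N)=\sum_{m=0}^d\delta_m(i\kappa)^{-m}N(N-1)\cdots(N-m+1).$$
The polynomial $\chi$ is nonzero and independent of $\nu$.

Take $N=3\ell_\nu/2$. For large $\nu$, the coefficient just computed is nonzero and has moderate reciprocal. The coefficients of the lower powers of $\lambda$ have a common moderate bound. Since moderate sequences are $o(\lambda_\nu)$, the coefficient of $t^{\omega+eN}$ in $F^\nu(t,\lambda_\nu)$ has modulus at least $\lambda_\nu^{N-1}$.

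But $\omega+eN\le2L-2s$ for large $\nu$. So (7.9) gives
$$\lambda_\nu^{3\ell_\nu/2-1}\le\lambda_\nu^{\ell_\nu+d+1},$$
which is impossible. ∎

### Adjoining one solution

The construction (7.4) depends on the equation, but not on any class containing its coefficients. It is important that the next result applies to all sufficiently moderate classes.

**Proposition 7.10.** *Let $b$ be admissible for $y$. Let $\mathcal C$ be any quasianalytic class of $b$-moderate functions that contains $f,g_1,\dots,g_q$. Then $\mathcal C$ and the components of $y$ generate a quasianalytic class.*

*Proof.* By Proposition 3.4, it is enough to show that these functions lift arcs. Consider a system with a formal solution. After introducing unknowns for any missing jet components, and translating, we can write it as
$$h(t,w)=0,\qquad Z_p(t,w):=j^ky(\gamma_p(t,w))-P_p(t,w)=0\quad(1\le p\le s).$$
Here $h$, $\gamma_p$ and $P_p$ are tuples of $\mathcal C$-germs at $0$, and the formal solution is an arc $\hat w$.

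Let $A$ be the ring of $\mathcal C$-germs at $0$ in $(t,w)$. After the substitution given by Lemma 3.1, we may assume that evaluation at $(t,\hat w)$ embeds $A$ in $\mathbb K$. Then $h=0$ identically.

If $\bar\gamma_p=\gamma_p(t,\hat w)$ is constant, then $\gamma_p$ and $P_p$ are constant, and $Z_p=0$ identically. If $\bar\gamma_p=\bar\gamma_{p'}$, then $\gamma_p=\gamma_{p'}$ and $P_p=P_{p'}$. Discarding redundant equations, we may therefore assume that the $\bar\gamma_p$ are nonconstant and distinct.

Let $V_p$ be the space of Lemma 4.5 for $\bar\gamma_p$, and take $l$ large. The linear forms vanishing on $V_p$ are the combinations of rows of $M_l(\bar\gamma_p)$ that involve only the $k$-jet. Since $M_l(\gamma_p)$ has entries in $A$, this space of forms is defined over the fraction field of $A$. Clearing denominators, we obtain matrices $L_p$ and $B_p$ over $A$ with
$$V_p=\ker_{\mathbb K}L_p,\qquad(L_p\ \ 0)=B_pM_l(\gamma_p).$$
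Since $g\cdot y=f$, we have
$$L_pZ_p=B_p\,j^lf(\gamma_p)-L_pP_p.$$
The right side has entries in $A$ and vanishes on the arc. Hence $L_pZ_p=0$ identically.

Choose a coordinate projection $\pi_p$ that maps $V_p$ isomorphically onto $\mathbb K^{\dim V_p}$. The rows of $L_p$ and $\pi_p$ together have a maximal minor, of size equal to the number of columns, that is nonzero on the arc. Along any smooth $w(t)$ with Taylor series $\hat w$, the equation $\pi_pZ_p=0$ therefore implies $Z_p=0$. So it remains to solve
$$G:=(\pi_1Z_1,\dots,\pi_sZ_s)=0.$$

We claim that the rows of $\partial_wG(t,\hat w)$ are independent over $\mathbb K$. Otherwise there is a nontrivial relation $(c_1,\dots,c_s)$ among them, with entries in $t\,\mathbb R[[t]]$. Put $\hat\mu_p=c_p\pi_p$, and omit the indices with $c_p=0$. Then conditions (1) and (2) of Lemma 7.7 hold. Condition (3) also holds, because $\hat\mu_p$ does not vanish on $V_p$. This contradiction proves the claim.

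Lemma 3.2 now gives the required smooth solution. If no equations remain, Borel's lemma suffices. ∎

### Adjoining all solutions

*Proof of Theorem 5.2.* Let $\mathcal S$ be a dominated subfamily of a quasianalytic class. With $A_k$ as in Definition 5.1, its members are moderate for the scale
$$b^0_\nu=\nu+\max\{A_k:k\le\ell_{\nu+1}\}.$$

By an *equation* we now mean a triple $\xi=(U,f,g)$ of smooth data, in any dimension, for which (4.1) has a smooth solution on $U$. There are continuum many equations. We can therefore label them by distinct $2$-adic integers $\tau(\xi)$.

We define increasing sets $\Xi_k$ of equations, and a solution $y^\xi$ for each of their members. Put $\Xi_0=\emptyset$. For a finite set $E\subset\Xi_k$, let $\mathcal C_E$ be the class generated by $\mathcal S$ and the components of the $y^\eta$, $\eta\in E$. Let $\Xi_{k+1}$ consist of the equations whose coefficients $f,g$ belong to some such $\mathcal C_E$.

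For each $\xi\in\Xi_{k+1}\setminus\Xi_k$, fix one such set $E$, and call its members the *parents* of $\xi$. Construct $y^\xi$ by (7.4), choosing its parameters so that, for all $\nu$ and $j$,
$$\beta^\xi_\nu\ge b^0_\nu,\qquad N^\xi_j\equiv\tau(\xi)\pmod{2^j},\qquad N^\xi_j>N^\eta_j\ \text{ for each parent }\eta.$$
Put $\Xi=\bigcup\Xi_k$. Call a subset of $\Xi$ *closed* if it contains the parents of its members. Every finite subset is contained in a finite closed one.

**Claim.** *If $E$ is finite and closed, then $\mathcal C_E$ is quasianalytic.*

We use induction on the number of elements of $E$. For $E=\emptyset$, the claim follows from the hypothesis on $\mathcal S$.

Otherwise, the congruences show that the integers $N_j^\xi$, $\xi\in E$, are distinct for large $j$. So there is $\xi\in E$ for which $N_j^\xi$ is strictly the largest for infinitely many $j$. Let $J$ be the union of the corresponding blocks.

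The equation $\xi$ is not a parent of any member of $E$. Hence $E'=E\setminus\{\xi\}$ is closed, and it contains the parents of $\xi$. Thus $\mathcal C_{E'}$ contains the coefficients of $\xi$, and it is quasianalytic by induction.

For $\nu\in J$, put
$$b_\nu=\max\big\{\beta_\nu^\xi,\ \lambda^\xi_{\nu-1},\ \lambda^\eta_\nu\ (\eta\in E')\big\}.$$
By (7.5) and Lemma 7.1, all members of $\mathcal C_{E'}$ are $b$-moderate. If $\nu\in I_j\subset J$ and $\eta\in E'$, then $N_j^\xi\ge N_j^\eta+1$, so that
$$\lambda^\xi_\nu\ge\exp_\nu(\lambda^\eta_\nu)\ge\exp_j(\lambda^\eta_\nu).$$
Together with (7.3), this shows that $b$ is admissible for $y^\xi$. Proposition 7.10 proves the claim.

Let $\mathcal Q$ be the class generated by $\mathcal S$ and the components of all the $y^\xi$, $\xi\in\Xi$. Any finite set of germs of $\mathcal Q$ belongs to some $\mathcal C_E$, with $E$ finite and closed. So $\mathcal Q$ is quasianalytic.

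Finally, let $I$ be an ideal of $\mathcal Q_a$. Since $\mathcal F_a$ is Noetherian, there are $g_1,\dots,g_q\in I$ that generate $I\mathcal F_a$. Let $f\in I$. By Lemma 4.3, $g\cdot y=f$ has a smooth solution on a neighbourhood $U$ of $a$. After shrinking $U$, the coefficients belong to some $\mathcal C_E$, and so $\xi=(U,f,g)$ belongs to $\Xi$. Then $f=g\cdot y^\xi$, with $y^\xi$ of class $\mathcal Q$. Hence $I=(g_1,\dots,g_q)$, and $\mathcal Q_a$ is Noetherian. ∎
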